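\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\LLL}{\mathcal L}
\newcommand{\WWW}{\mathcal W}
\newcommand{\KKK}{\mathcal K}
\newcommand{\OOO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Products of complex Fermat varieties]
{On the integral Hodge conjecture for\\ products of complex Fermat varieties}
\author{Claude}
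\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the complex Fermat variety of dimension $n$ and degree $m>2$.
We prove that, for every $m$ and all sufficiently large even $n$, the integral
Hodge conjecture fails for $X\times X$. In degree $6$ it already fails for
$n=3$, and in degree $3$ for $n=5$. The obstruction is a congruence, at a prime
dividing $m$, for the classes of algebraic cycles in the Jacobian ring.
\end{abstract}

\maketitle

\section{Introduction}

Cohomology has integer coefficients whenever no others are displayed.

Let $X=X^n_m$ be the complex Fermat variety
$$
x_1^m+\dots+x_N^m=0,\qquad N:=n+2,
$$
of dimension $n$ and degree $m$ in $\PP^{n+1}$. The groups $H^j(X)$ are torsion
free, and for $j\ne n$ they are generated by classes of linear sections or of
linear subspaces. Hence the integral Hodge conjecture for $X\times X$ in degree
$2n$ says exactly that every endomorphism of the Hodge structure $H^n(X)$ is
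induced by an algebraic cycle.

With rational coefficients, the Hodge conjecture was proved for Fermat varieties
of prime degree by Ran~\cite{Ran} and Shioda~\cite{Shioda}, and Shioda also
treated arbitrary products of such varieties. The cohomology of $X$ comes, through
correspondences, from that of products of Fermat curves~\cite{SK}. Thus the recent
theorem on abelian varieties with complex multiplication~\cite{OpenAI} gives the
rational Hodge conjecture for all products of Fermat varieties.

The integral question goes back to Aoki and Shioda~\cite{AS}.
Degtyarev~\cite{Deg} proved that the lines generate the Picard group of a Fermat
surface of degree prime to~$6$. Degtyarev and Shimada~\cite{DS} conjectured that
the standard linear subspaces span a primitive sublattice of $H^n(X)$ for all even
$n$, which implies the integral Hodge conjecture for $X$ when $m$ is prime.
Computations in~\cite{DS} and~\cite{AMV} confirm this for several pairs $(n,m)$.

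Here we show that the integral form of Shioda's theorem on products is false in
every degree $m>2$. Given a prime $p$, call a cohomology class
\emph{$p$-algebraic} if its product with some integer prime to $p$ is the class of
an algebraic cycle.

\begin{theorem}[see Section~\ref{subsec:main}]\label{thm:main}
Let $q\ge3$ be a power of a prime $p$ such that $q\mid m$ and $p\nmid m/q$.
Let $n\ge pq^3$, and assume that $n$ is even if $p=2$. Then
$H^n(X)\otimes H^n(X)\subset H^{2n}(X\times X)$ contains a Hodge class that is not
$p$-algebraic.
\end{theorem}

Every $m>2$ has such a divisor $q$. For many degrees, a much smaller dimension
suffices.

\begin{theorem}[see Sections~\ref{subsec:cubic} and~\ref{subsec:two}]\label{thm:small}
The conclusion of Theorem~\ref{thm:main} also holds in the following cases:
\begin{itemize}
\item[(a)] $p=3$, $m\equiv\pm3\bmod 9$, and $n\ge5$ is odd;
\item[(b)] $p=2$, $m\equiv2\bmod4$, $m>2$, and $n\ge3$ is odd.
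\end{itemize}
In particular, the integral Hodge conjecture fails for the square of the Fermat
cubic fivefold and for the square of the Fermat sextic threefold.
\end{theorem}

Quadrics have cell decompositions, and $pq^3\le m^4$. Hence we obtain the
following.

\begin{corollary}\label{cor:main}
The integral Hodge conjecture holds for the squares of all Fermat varieties of
degree $m$ if and only if $m\le2$. For $m>2$ and every even $n\ge m^4$, some
endomorphism of the integral Hodge structure $H^n(X)$ is not induced by an
algebraic correspondence.
\end{corollary}

The varieties in these counterexamples are defined over $\Q$, simply connected,
and have torsion free cohomology. By the rational results above, which are not
used in our proofs, each of our classes has a nonzero algebraic multiple.

We do not decide the integral Hodge conjecture for a single Fermat variety, and
our results do not contradict the conjecture of~\cite{DS}. The obstruction uses in
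an essential way that a cycle on $X\times X$ satisfies two separate Fermat
equations.

We close the introduction with the earlier work nearest to ours.

Benoist and Ottem~\cite{BO} disproved the integral Hodge conjecture for products
of an Enriques surface with a very general curve; see~\cite{Shen,Kok} for products
with hypersurfaces. Those classes come from torsion in the cohomology of one
factor. Counterexamples over number fields were obtained by reduction modulo a
prime by Totaro~\cite{Totaro}, following Koll\'ar and Hassett--Tschinkel, and by
Diaz~\cite{Diaz}, following Bloch and Esnault. The use of inseparable
degenerations of hypersurfaces goes back to Koll\'ar~\cite{Kollar}.

The description of Hodge cohomology classes by elements of the Jacobian ring is
due to Griffiths and Carlson--Griffiths~\cite{CG}. Formulas for the element
attached to a cycle were given by Villaflor~\cite{Vil} for complete intersections
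and by Favero and Kelly~\cite{FK} for coherent sheaves, the latter being a version
of the Kapustin--Li formula. We construct this element from local cohomology, in a
way that works over any base.

The use of Steinberg modules in Lemma~\ref{lem:steinberg} is a familiar device of
invariant theory in positive characteristic, as in~\cite{Haboush}.

\medskip
{\noindent\bf Notation.}
We put $\eta:=e^{\pi\sqrt{-1}/m}$ and $\zeta:=\eta^2$. The hyperplane class is
$h$. Differential forms are relative to the base ring under consideration.

\section{An outline of the proof}\label{sec:outline}

From now on $m>2$. For $M\ge1$, put $F:=x_1^m+\dots+x_M^m$, and let
$C_M\subset\C^M$ be the cone $F=0$. The group
$$
V:=H^1(\C,\{\re x^m>0\})
$$
is free of rank $m-1$. The rotation $x\mapsto\zeta x$ induces an automorphism
$\gamma$ of $V$ with simple eigenvalues $\zeta^a$, $1\le a\le m-1$. By Pham's
theorem~\cite{Pham}, the cross product gives an isomorphism
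$$
V^{\otimes M}=H^M(\C^M,\{\re F>0\}),
$$
and this pair has no other cohomology. A permutation of the coordinates acts on
$V^{\otimes M}$ by permuting the factors and multiplying by its sign. We also write
$\gamma$ for the diagonal action.

Restriction defines a homomorphism
$$
\kappa\colon H^{\BM}_M(C_M)=H^M_{C_M}(\C^M)\to V^{\otimes M}.
$$
In particular, a cone $W\subset C_M$ of dimension $M/2$ has a class $\kappa(W)$.
We use the same letter for the composite of $\kappa$ with the pull-back
$$
H^n(X)\to H^n(C_N\setminus0)=H^{\BM}_N(C_N).
$$

\begin{lemma}\label{lem:kappa}
The image of $\kappa\colon H^n(X)\to V^{\otimes N}$ is $(V^{\otimes N})^\gamma$.
If $n>0$, the kernel is $\Z h^{n/2}$ for $n$ even and zero for $n$ odd.
\end{lemma}

\begin{proof}
Multiplication by $h$ is injective on $H^{n-1}(X)$. By the Gysin sequence,
$H^n(X)\to H^n(C_N\setminus0)$ is therefore onto, with kernel $hH^{n-2}(X)$.
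The remaining map is the restriction from
$H^N_{C_N}(\C^N)=H^{N-1}(\C^N\setminus C_N)$ to the Milnor fiber $F=1$, whose
monodromy is $\gamma$. By the Wang sequence, it is onto the invariants, and it is
injective for $N\ge3$.
\end{proof}

Let $(x,y)$ be the coordinates on $\C^N\times\C^N$. Since
$C_N\times C_N\subset C_{2N}$, we obtain in the same way a map
$$
\kappa\colon H^{2n}(X\times X)\to V^{\otimes N}\otimes V^{\otimes N}.
$$
It equals $\pm\kappa\otimes\kappa$ on $H^n(X)\otimes H^n(X)$. It sends the class of
an $n$-dimensional subvariety $Z$ to $\kappa(W)$, where $W\subset C_N\times C_N$
is the $N$-dimensional \emph{bicone} over $Z$.

Let $L\subset C_2$ be the line $x_2=\eta x_1$, and put
$c:=\kappa(L)\in V\otimes V$. Choose eigenvectors $e_a\in V_\C$ with
$\gamma e_a=\zeta^ae_a$. Since $c$ is $\gamma$-invariant, we can write
$c=\sum c_a\,e_a\otimes e_{m-a}$. By Lemma~\ref{lem:kappa} with $n=0$, the
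translates of $c$ span $(V\otimes V)^\gamma$, so all $c_a$ are nonzero. The
transposition of the coordinates takes $L$ to the line $x_2=\eta^{-1}x_1$, whence
$-c_{m-a}=\zeta^{-a}c_a$.

Now consider the Jacobian module $R:=\C[x]\,dx/(x^{m-1}dx)$, with the basis
$\ve_a:=x^{a-1}dx$, $1\le a\le m-1$, and the action $\gamma\ve_a=\zeta^a\ve_a$.
Put
$$
\hat c:=\sum_{a=1}^{m-1}\eta^a\,\ve_a\otimes\ve_{m-a}.
$$
The coefficients $\eta^a$ satisfy the same relation as the $c_a$. Hence, by
rescaling the $e_a$, we can fix an isomorphism
$$
\theta\colon V_\C\to R,\qquad \theta\gamma=\gamma\theta,\qquad \theta(c)=\hat c.
$$
We extend $\theta$ to all tensor constructions.

A \emph{standard cone} is an image of $L^N\subset C_{2N}$ under a permutation of
the $2N$ coordinates and their multiplication by $m$-th roots of unity. These are
the cones over the standard subspaces of~\cite{DS}. Their classes span a subspace
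$\LLL\subset V_\C^{\otimes2N}$ defined over $\Q$. A basis of $\LLL$ is formed by the
tensors $e_{a_1}\otimes\dots\otimes e_{a_{2N}}$ whose indices can be split into
pairs with sum $m$. Equivalently, $\LLL$ is the space of invariants of the group
$$
T:=\{g\in\GL(V_\C)\mid g\gamma=\gamma g,\ (g\otimes g)c=c\}.
$$

\begin{lemma}\label{lem:hodge}
If $z\in H^n_\prim(X)\otimes H^n_\prim(X)$ and $\kappa(z)\in\LLL$, then $z$ is a
Hodge class.
\end{lemma}

\begin{proof}
The map $\kappa$ is equivariant and injective on primitive classes. The part of
$H^n_\prim(X,\C)$ with character $(a_1,\dots,a_N)$ has Hodge type $(N-1-j,j-1)$,
where $mj=\sum a_i$; see~\cite{Shioda}. For a character occurring in $\LLL$, the
values of $j$ on the two factors add up to $N$.
\end{proof}

The \emph{degree} of $\ve_{a_1}\otimes\dots\otimes\ve_{a_M}$ is $\sum a_i$. By the
\emph{coefficients} of an element of $R^{\otimes 2N}$ we mean those with respect to
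the basis of such monomials. Our obstruction is the following.

\begin{theorem}[see Section~\ref{sec:red}]\label{thm:cong}
Let $Z$ be a cycle of dimension $n$ on $X\times X$ such that $\kappa(Z)\in\LLL$.
Assume that the components of $Z$ are defined over a number field $K\subset\C$
containing $\eta$. Let $(O,\mm)$ be the local ring of $K$ at a prime above $p$,
where $p\mid m$. Then all coefficients of $\theta\kappa(Z)$ lie in $O$, and the
following hold.
\begin{itemize}
\item[(a)] Suppose that $m$ is a power of $p$. Then the coefficient of a monomial
lies in $\mm$ unless $N$ is even and the first $N$ factors of the monomial have
degree $mN/2$.
\item[(b)] Suppose that $p=2$, that $m=2m'$ with $m'$ odd, and that $N\ge5$ is
odd. Then the coefficient of a monomial lies in $\mm$ if its indices are congruent
modulo $m'$ to
\begin{equation}\label{eq:chi}
\chi:=(1,1,-1,-1,0,\dots,0;\ -1,-1,1,1,0,\dots,0).
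\end{equation}
\end{itemize}
\end{theorem}

Every algebraic class on $X\times X$ is represented by a cycle defined over
$\overline{\Q}$, because each component of the Hilbert scheme has
$\overline{\Q}$-points. So the assumption on $K$ is no restriction.

In Section~\ref{sec:jac}, we identify $\theta\kappa(Z)$ with an element defined by
the equations of $Z$. In Section~\ref{sec:red}, we study the reduction of this
element modulo $\mm$. In Section~\ref{sec:classes}, we construct integral Hodge
classes that violate the congruences.

\section{Classes of cones in the Jacobian module}\label{sec:jac}

\subsection{Fundamental classes}

Let $A$ be a regular scheme and $Y\subset A$ a closed subset of codimension $d$.
For a vector bundle $E$, one has $H^i_Y(A,E)=0$ for $i<d$, and an element of
$H^d_Y(A,E)$ is determined by its values at the generic points of $Y$. We use these
facts freely. The next lemma is standard over a field; we include the argument
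over a valuation ring.

\begin{lemma}\label{lem:fund}
Let $D$ be a field or an excellent discrete valuation ring, $A$ an affine space
over $D$, and $W\subset A$ an integral closed subscheme of codimension $d$, flat
over $D$. There is a unique class $[W]\in H^d_W(A,\Omega^d)$ whose value at the
generic point of $W$ is the symbol
$$
\frac{df_1\wedge\dots\wedge df_d}{f_1\cdots f_d},
$$
where $f_1,\dots,f_d$ generate the ideal of $W$ at that point.

If $D$ is a valuation ring with perfect residue field, the restriction of $[W]$ to
the special fiber is an integral linear combination of the classes of the
components of the special fiber of $W$.
\end{lemma}

\begin{proof}
The group $H^d_W(A,\Omega^d)$ is unchanged if we remove from $A$ a closed subset of
codimension at least $d+2$. We may thus assume that the normalization $\widetilde W$
of $W$ is regular. It is finite over $A$, so it admits a closed embedding in some
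$A\times\PP^r$. This embedding is regular. The symbols of its local equations do not
depend on the choice of equations, and they glue to a class in
$H^{d+r}_{\widetilde W}(A\times\PP^r,\Omega^{d+r})$. Project to
$\Omega^d_A\boxtimes\Omega^r_{\PP^r}$ and apply the trace map of $\PP^r$. Over a
dense open subset of $W$, the scheme $\widetilde W$ is a graph. Hence the resulting
class has, up to sign, the required generic value.

The trace map commutes with passage to the special fiber. Let $\pi$ be a
uniformizer of $D$, and let $Y$ be a component of the special fiber of
$\widetilde W$. At the generic point of $Y$, let $g_1,\dots,g_{d+r}$ be equations of
$\widetilde W$, and let $\varpi$ complete them to a regular system of parameters.
Write
$$
\pi=u\varpi^e+\sum a_ig_i,\qquad u\ \text{a unit}.
$$
If $e=1$, the symbol reduces to $[Y]$. If $e>1$, some $a_i$, say $a_1$, is a unit,
because the special fiber of $A\times\PP^r$ is regular. Modulo $\pi$, the ideal
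$(g_1,\dots,g_{d+r})$ then equals $(\varpi^e,g_2,\dots,g_{d+r})$, and the symbol
reduces to $e[Y]$. Finally, over a perfect field, fundamental classes in Hodge
cohomology with supports are compatible with proper push-forward of
cycles~\cite[Section~3]{CR}.
\end{proof}

The formula for the generic value shows that
\begin{equation}\label{eq:kill}
df\wedge[W]=0\quad\text{for every function $f$ vanishing on $W$.}
\end{equation}

\subsection{The element $Q$}

Let $A$ be an affine open subset of the affine space of dimension $2d$ over a
regular ring $\Lambda$. Let $Y\subset A$ be closed of codimension $d$, and let
$\omega$ be a $1$-form on $A$. Consider the complex
$$
K_\omega:=(\Omega^d\xrightarrow{\omega\wedge}\Omega^{d+1}\xrightarrow{\omega\wedge}
\cdots\xrightarrow{\omega\wedge}\Omega^{2d})
$$
in degrees $d,\dots,2d$. As local cohomology vanishes below degree $d$, we have
$$
\HH^{2d}_Y(A,K_\omega)=\{\xi\in H^d_Y(A,\Omega^d)\mid\omega\wedge\xi=0\}.
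$$
Forgetting the supports, we attach to each such $\xi$ an element
$$
Q(\xi,\omega)\in\HH^{2d}(A,K_\omega)=\Omega^{2d}(A)/\omega\wedge\Omega^{2d-1}(A).
$$
The following properties are immediate from the definition.
\begin{itemize}
\item[(Q1)] The element $Q(\xi,\omega)$ is linear in $\xi$. Its formation commutes
with isomorphisms, with restriction to affine open subsets, and with changes of
$\Lambda$ that preserve the codimension of $Y$.
\item[(Q2)] For $u\in\Lambda^\times$, one has $Q(\xi,u\omega)=u^dQ(\xi,\omega)$.
\item[(Q3)] The element $Q$ is compatible with external products, up to a sign
depending only on the dimensions.
\end{itemize}

Take $\Lambda=\C$, $M=2d$, and $\omega=\sum x_i^{m-1}dx_i=dF/m$. Then
$\Omega^M/\omega\wedge\Omega^{M-1}=R^{\otimes M}$, and permutations act on this space
with the same signs as on $V^{\otimes M}$. By~\eqref{eq:kill}, a cone $W\subset C_M$
of dimension $d$ has a class
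$$
Q(W):=Q([W],\omega)\in R^{\otimes M}.
$$
For the line $L$, with equation $f:=x_2-\eta x_1$, we obtain
\begin{equation}\label{eq:line}
\pm Q(L)=\omega\wedge\frac{df}{f}
=\frac{x_1^{m-1}+\eta x_2^{m-1}}{x_2-\eta x_1}\,dx_1\wedge dx_2=\hat c.
\end{equation}

\begin{proposition}\label{prop:compare}
Let $W$ be a linear combination of $N$-dimensional cones in $C_{2N}$ such that
$\kappa(W)\in\LLL$. Then $Q(W)=\pm\theta\kappa(W)$, the sign depending only on $N$.
\end{proposition}

\begin{proof}
For $W=L^N$ this follows from~\eqref{eq:line} and (Q3). By equivariance, it holds
with the same sign for all standard cones. Subtracting a combination of standard
cones from $W$, we see that it suffices to prove that $\kappa(W)=0$ implies $Q(W)=0$.

Put $A:=\C^{2N}$, $A^\circ:=A\setminus0$, and $C^\circ:=C_{2N}\setminus0$. The form
$\omega$ has no zeros on $A^\circ$. Hence $K_\omega$ restricts to a resolution of
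$\KKK[-N]$, where $\KKK:=\omega\wedge\Omega^{N-1}$ is a vector bundle. The restriction
map
$$
\HH^{2N}(A,K_\omega)\to H^N(A^\circ,\KKK)
$$
is injective, since the cohomology of $K_\omega$ with supports at the origin lies in
degrees at least $3N$. Consider the residue sequence
$$
0\to\KKK\to F^{-1}\KKK\to\Omega^{N-1}_{C^\circ}\to0,\qquad
\frac{dF}{F}\wedge\alpha\mapsto\alpha|_{C^\circ}.
$$
Its connecting homomorphism takes the fundamental class of $W$ in $C^\circ$ to
$\pm[W]$, as one sees on symbols with $f_1=F$. Therefore $Q(W)$ vanishes as soon as
the class of $W$ in $H^{N-1}(C^\circ,\Omega^{N-1})$ does.

The latter class is the pull-back of the class of the projectivization of $W$ in
the Fermat variety of dimension $2N-2$. If $\kappa(W)=0$, that class is a multiple of
$h^{N-1}$ by Lemma~\ref{lem:kappa}, and the pull-back of $h$ to $C^\circ$ is zero.
\end{proof}

\section{Reduction modulo $p$}\label{sec:red}

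This section is devoted to the proof of Theorem~\ref{thm:cong}. Write $m=qm'$, where
$q>1$ is a power of $p$ and $p\nmid m'$. Let $k$ be an algebraic closure of $O/\mm$.
We put
$$
\omega_x:=\sum_{i=1}^Nx_i^{m-1}dx_i,\qquad
\nu_x:=\sum_{i=1}^Nx_i^{m'-1}dx_i,\qquad
\Phi(x):=\sum_{i=1}^Nx_i^{m'},
$$
and similarly in the variables $y$.

Let $W$ be the bicone over a component of $Z$, and let $\WWW$ be its closure in the
affine space over $O$. Both $F(x)$ and $F(y)$ vanish on $W$. Hence $\omega_x$ and
$\omega_y$ annihilate $[\WWW]$: this can be checked at the generic point, where we
may divide~\eqref{eq:kill} by $m$. It follows that $Q(W)=Q([\WWW],\omega_x+\omega_y)$
has coefficients in $O$. With Proposition~\ref{prop:compare}, this proves the first
assertion of the theorem.

By Lemma~\ref{lem:fund} and (Q1), the reduction of $Q(W)$ is a linear combination of
the elements $Q([W_0],\omega_x+\omega_y)$, where $W_0$ runs over those components of
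$\WWW_k$ that occur in the reduction of $[\WWW]$ with a coefficient nonzero in $k$.
Looking at the generic point of such a component, we see that $\omega_x$ and
$\omega_y$ annihilate $[W_0]$. Furthermore, $F=\Phi^q$ over $k$. Thus $\Phi(x)$ and
$\Phi(y)$ vanish on $W_0$, and $\nu_x$ and $\nu_y$ annihilate $[W_0]$ as well.

It therefore suffices to prove the vanishing statements (a) and (b) for
$Q([W_0],\omega_x+\omega_y)$, where $W_0$ is an irreducible $N$-dimensional bicone over
$k$ such that
\begin{equation}\label{eq:adm}
\Phi(x)=\Phi(y)=0\ \text{on $W_0$},\qquad
\omega_x\wedge[W_0]=\omega_y\wedge[W_0]=0.
\end{equation}

The forms $\nu_x$ and $\nu_y$ give a deformation that has no counterpart in
characteristic zero. Over $\Lambda:=k[t_1^{\pm1},t_2^{\pm1},s_1,s_2]$, we put
$$
Q(t,s):=Q\bigl([W_0],\ t_1(\omega_x-s_1\nu_x)+t_2(\omega_y-s_2\nu_y)\bigr).
$$
After dropping the factor $dx\,dy$, this is an element of the ring
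$$
J:=\Lambda[x,y]\big/
\bigl(x_i^{m'-1}(x_i^{m-m'}-s_1),\ y_i^{m'-1}(y_i^{m-m'}-s_2)\bigr),
$$
which is free over $\Lambda$ on the monomials with all exponents at most $m-2$. By
(Q2), it is homogeneous of degree $N$ in $(t_1,t_2)$. The element that we want to
study is its value at $t=(1,1)$, $s=(0,0)$.

Specialize $s_1,s_2$ to nonzero elements of $k$. Then $J$ splits into factors indexed
by the pairs $(b,b')$, where $b$ is a zero of $\omega_x-s_1\nu_x$ and $b'$ is a zero of
$\omega_y-s_2\nu_y$. Let $I$ and $I'$ be the sets of indices of the vanishing
coordinates of $b$ and $b'$; they are empty if $m'=1$. Since $p\nmid m-m'$, the nonzero
roots of $x^{m-1}-s_1x^{m'-1}$ are simple. So the factor at $(b,b')$ is
$$
J_{b,b'}=k[t_1^{\pm1},t_2^{\pm1}][x_i,y_j\mid i\in I,\ j\in I']\big/
(x_i^{m'-1},y_j^{m'-1}),
$$
and the projection onto it replaces the other variables by the coordinates of $b$ and
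$b'$. For an exponent $\beta\in\{0,\dots,m'-2\}^I$, we put
$$
w(b,\beta):=\frac{N-|I|}2+\sum_{i\in I}\frac{\beta_i+1}{m'}.
$$

\begin{lemma}\label{lem:weights}
Suppose that the monomial $t_1^jt_2^{N-j}x^\beta y^{\beta'}$ occurs in the projection
of $Q(t,s)$ to $J_{b,b'}$. Then
$$
\Phi(b)=\Phi(b')=0,\qquad j\le w(b,\beta),\qquad N-j\le w(b',\beta').
$$
\end{lemma}

\begin{proof}
If $(b,b')\notin W_0$, the projection is zero, as we see by restricting to a
neighborhood of $(b,b')$ disjoint from $W_0$. This gives the first assertion. By
symmetry, it remains to prove that $j\le w(b,\beta)$.

Let $D:=k[\lambda]_{(\lambda)}$. Over $k(\lambda)$, consider the change of coordinates
$\varphi$ given by
$$
x_i=\lambda^2x_i'\quad(i\in I),\qquad x_i=b_i+\lambda^{m'}x_i'\quad(i\notin I),
$$
with $y$ unchanged. The form
$$
\omega':=\lambda^{-2m'}\varphi^*(\omega_x-s_1\nu_x)
$$
has coefficients in $D[x']$. Its coefficient at $dx_i'$ is divisible by
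$(x_i')^{m'-1}$ for $i\in I$, and by $x_i'$ for $i\notin I$.

Let $\WWW'$ be the closure of $\varphi^{-1}(W_0)$ in the affine space over $D$. The
class $[\WWW']$ of Lemma~\ref{lem:fund} is annihilated by $\omega'$ and by
$\omega_y-s_2\nu_y$, since this is so at the generic point. Hence
$$
Q':=Q\bigl([\WWW'],\ t_1\omega'+t_2(\omega_y-s_2\nu_y)\bigr)
$$
is defined over $D[t_1^{\pm1},t_2^{\pm1}]$. In $Q'$, set $x_i'=0$ for $i\notin I$ and
$y_i=b_i'$ for $i\notin I'$, and take the coefficient of
$(x')^\beta y^{\beta'}dx'\,dy$. By the divisibility just noted, this gives a
well-defined element of $D[t_1^{\pm1},t_2^{\pm1}]$.

We compute this element over $k(\lambda)$. There, by (Q1), we have
$Q'=\varphi^*Q((\lambda^{-2m'}t_1,t_2),s)$. Moreover,
$$
\varphi^*(x^\beta dx)=\lambda^{2m'w(b,\beta)}(x')^\beta dx'.
$$
Write $\sum_ja_jt_1^jt_2^{N-j}$, with $a_j\in k$, for the coefficient of
$x^\beta y^{\beta'}$ in the projection of $Q(t,s)$. Then our element equals
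$$
\sum_ja_j\,\lambda^{2m'(w(b,\beta)-j)}\,t_1^jt_2^{N-j}.
$$
It has no pole at $\lambda=0$, so $a_j=0$ for $j>w(b,\beta)$.
\end{proof}

\subsection{Proof of Part (a) of Theorem~\ref{thm:cong}}

Here $m'=1$, so that all the weights $w$ are equal to $N/2$. By
Lemma~\ref{lem:weights}, only the monomial $t_1^{N/2}t_2^{N/2}$ can occur in $Q(t,s)$
when $s_1s_2\ne0$. The coefficients of $Q(t,s)$ are polynomials in $s$, so the same is
true for $s=0$. In particular, $Q(t,0)=0$ if $N$ is odd.

Let $N$ be even. For $u\in k^\times$, the map $(x,y)\mapsto(ux,y)$ preserves $W_0$ and
multiplies $\omega_x$ by $u^m$. Hence it pulls $Q(t,0)$ back to
$$
Q((u^mt_1,t_2),0)=u^{mN/2}Q(t,0).
$$
On the other hand, it multiplies a monomial whose first $N$ factors have degree
$\delta$ by $u^\delta$. Thus only monomials with $\delta=mN/2$ occur.\qed

\subsection{Proof of Part (b) of Theorem~\ref{thm:cong}}

Let $G$ be the group of diagonal matrices of size $2N$ whose entries are $m'$-th roots
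of unity. It has odd order, and it preserves $\omega_x,\omega_y,\nu_x,\nu_y$ and the
conditions~\eqref{eq:adm}. Let $Q^\chi(t,s)$ be the component of $Q(t,s)\,dx\,dy$ with
the character~\eqref{eq:chi}. It is a linear combination of the elements $Q(t,s)$
attached to the translates of $W_0$ under $G$. So Lemma~\ref{lem:weights} applies to
$Q^\chi(t,s)$.

Suppose that $s_1s_2\ne0$ and that $t_1^jt_2^{N-j}x^\beta y^{\beta'}$ occurs in the
projection of $Q^\chi(t,s)$ to $J_{b,b'}$. For $i\in I$, we have
$\beta_i+1\equiv\chi_i\bmod m'$ and $0<\beta_i+1<m'$. Hence $I\subset\{1,2,3,4\}$, and
the numbers $(\beta_i+1)/m'$ are equal to $1/m'$ for $i=1,2$ and to $1-1/m'$ for
$i=3,4$.

For $i\notin I$, we have $b_i^{m'}=s_1$. Therefore $0=\Phi(b)=(N-|I|)s_1$, and $|I|$ is
$1$ or $3$. In both cases,
$$
w(b,\beta)-\frac{N-1}2\in\Bigl\{\frac1{m'},\ 1-\frac1{m'}\Bigr\}.
$$
Since $j$ is an integer, $j\le(N-1)/2$. In the same way $N-j\le(N-1)/2$, which is
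absurd. Thus $Q^\chi(t,s)=0$ for $s_1s_2\ne0$, and hence also for $s=0$.\qed

\section{The non-algebraic classes}\label{sec:classes}

\subsection{Preliminaries}

We shall first write down invariant polynomials, and then convert them into tensors.
The usual symmetrization is useless for this purpose, since it vanishes modulo $p$ on
$p$-th powers. The following lemma replaces it.

\begin{lemma}\label{lem:steinberg}
Let $E$ be the standard representation of the group scheme $\GL_r$ over $\Z_{(p)}$,
where $r\ge2$. Let $q'$ be a power of $p$, let $1\le e<q'$, and put
$l:=(q'-1)r(r-1)/2$. There is an equivariant homomorphism
$$
\iota\colon\Sym^eE\to E^{\otimes l}\otimes(E^\vee)^{\otimes(l-e)}
$$
that is injective modulo $p$. For $r=2$, such a homomorphism also exists when
$(p,e,l)$ is $(3,3,5)$ or $(2,2,3)$.
\end{lemma}

\begin{proof}
For a partition $\rho$ with at most $r$ parts, the Schur module $S_\rho(E)$ is a free
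quotient of $E^{\otimes|\rho|}$. The sum of all $S_\rho(E)$ is a graded ring. It is
realized by minors of a generic matrix, also after reduction modulo $p$, so that its
reduction is a domain~\cite[Chapters 8, 9]{Fulton}. Take
$$
\rho:=(q'-1)(r-1,\dots,1,0),\qquad\rho':=\rho-(e,0,\dots,0).
$$
Then $\rho'$ is a partition, and multiplication gives a map
$$
\Sym^eE\to S_\rho(E)\otimes S_{\rho'}(E)^\vee
$$
that is injective modulo $p$. The inclusion of $S_{\rho'}(E)^\vee$ in
$(E^\vee)^{\otimes(l-e)}$ is also injective modulo $p$.

The reduction of $S_\rho(E)$ is a Steinberg module, and hence is
simple~\cite[II.3.18]{Jantzen}. The canonical map from the Weyl module
$S_\rho(E^\vee)^\vee$ to $S_\rho(E)$ is nonzero modulo $p$, so it is an isomorphism.
Thus $S_\rho(E)$ embeds in $E^{\otimes l}$, injectively modulo $p$, and we obtain $\iota$.

In the last two cases, take $\rho=(l)$ and $\rho'=(l-e)$. All the binomial
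coefficients $\binom li$ are prime to $p$. Hence the polarization map
$\Sym^lE\to E^{\otimes l}$ is defined over $\Z_{(p)}$ and is injective modulo $p$.
\end{proof}

Being equivariant for the group scheme, $\iota$ is defined for every free module of
rank $r$ over a $\Z_{(p)}$-algebra. It commutes with isomorphisms and with extension of
scalars.

We also note a reduction. If $q\mid m$ and $p\nmid m/q$, raising the coordinates to the
power $m/q$ gives a finite morphism
$$
f\colon X^n_m\times X^n_m\to X^n_q\times X^n_q
$$
of degree prime to $p$. Since $f_*f^*=\deg f$, the pull-back of a Hodge class that is not
$p$-algebraic is again not $p$-algebraic. So, in Theorem~\ref{thm:main} and in Part~(a)
of Theorem~\ref{thm:small}, we may assume that $m$ is a power of $p$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:main}

Let $m=q$. Put $e:=m$ if $n\equiv m\bmod2$, and $e:=2m$ otherwise; the second case
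arises only for odd $p$. Then $e\equiv n\bmod2$ and $e<pm$. We apply
Lemma~\ref{lem:steinberg} with $r=m-1$ and $q'=pm$, and put
$$
N_0:=2l-e=(pm-1)(m-1)(m-2)-e.
$$
By the assumption on $n$, we have $N=N_0+4+2v$ for some integer $v\ge0$.

Let $E:=V\otimes\Z_{(p)}$. In the commutative ring $\Sym E\otimes\Sym E$, consider the
element
$$
P:=\Bigl(\prod_{j=0}^{m-1}(\gamma^j\otimes1)c\Bigr)^{e/m}\in\Sym^eE\otimes\Sym^eE.
$$
Each of $\gamma\otimes1$ and $1\otimes\gamma$ permutes the factors of the product, and so
fixes $P$. The group $T$ fixes each factor.

Contraction with the first factor of $c$ is a map $c^\sharp\colon E^\vee\to E$, which
commutes with $\gamma$ and $T$. Applying it to the dual factors in
Lemma~\ref{lem:steinberg}, we obtain a map $\bar\iota\colon\Sym^eE\to E^{\otimes N_0}$.
Then
\begin{equation}\label{eq:z0}
z_0:=(\bar\iota\otimes\bar\iota)(P)\in(E^{\otimes N_0})^\gamma\otimes(E^{\otimes N_0})^\gamma,
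\end{equation}
and $z_0$ is $T$-invariant.

Append $c^{\otimes(2+v)}$ to each of the two factors of $z_0$. By Lemma~\ref{lem:kappa},
the result, multiplied by a suitable integer $u$ prime to $p$, is $\kappa(\tilde z)$ for
some $\tilde z\in H^n(X)\otimes H^n(X)$. Let $\sigma$ be the automorphism of $X$
transposing the coordinates $x_{N_0+2}$ and $x_{N_0+3}$, and put
$$
z:=\bigl((\sigma^*-1)\otimes(\sigma^*-1)\bigr)\tilde z.
$$
As $\sigma^*$ fixes $h$ and acts trivially on $H^{n+2}(X)$, the class $z$ lies in
$H^n_\prim(X)\otimes H^n_\prim(X)$. The tensor $\kappa(z)$ is obtained from $uz_0$ by
appending to each factor the element
$$
c':=-(c_{12}c_{34}+c_{13}c_{24})\otimes c^{\otimes v},
$$
where $c_{ij}$ denotes $c$ placed in the positions $i$ and $j$. This tensor is
$T$-invariant, so it lies in $\LLL$. By Lemma~\ref{lem:hodge}, $z$ is a Hodge class.

Suppose that $z$ is $p$-algebraic. Enlarging $u$, we may assume that it is the class of a
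cycle $Z$, and we choose $(O,\mm)$ as in Theorem~\ref{thm:cong}. The construction of $z_0$
and $c'$ is natural in the triple $(E,\gamma,c)$. Hence $\theta(z_0)$ and $\theta(c')$ are
given by the same formulas applied to
$$
\Bigl(\bigoplus_aO\ve_a,\ \gamma,\ \hat c\Bigr).
$$
We reduce them modulo $\mm$.

Since $m$ is a power of $p$, the automorphism $\gamma$ reduces to the identity, and
$\theta(P)$ reduces to $\hat c^{\,e}$. The part of $\hat c^{\,e}$ of lowest degree in the
first factor is $\eta^e\,\ve_1^e\otimes\ve_{m-1}^e$. The map $\hat c^\sharp$ takes
$\ve_a^\vee$ to $\eta^a\ve_{m-a}$, and $\iota$ preserves the weights of the diagonal torus.
Therefore $\bar\iota$ is injective modulo $\mm$ and raises the degree by $(l-e)m$. It
follows that the reduction of $\theta(z_0)$ has a nonzero part whose degree in the first
factor is
$$
e+(l-e)m<\frac{em}2+(l-e)m=\frac{mN_0}2.
$$
This is where we use $m>2$.

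The element $\theta(c')$ is homogeneous of degree $m(N-N_0)/2$. It is nonzero modulo
$\mm$, since $\ve_1\otimes\ve_{m-1}\otimes\ve_1\otimes\ve_{m-1}$ occurs with a unit
coefficient in $\hat c_{12}\hat c_{34}$ and does not occur in $\hat c_{13}\hat c_{24}$. Thus
$\theta\kappa(Z)$ has a unit coefficient at a monomial whose first $N$ factors have degree
less than $mN/2$. This contradicts Part~(a) of Theorem~\ref{thm:cong}.\qed

\subsection{Proof of Part (a) of Theorem~\ref{thm:small}}\label{subsec:cubic}

Let $m=3$, so that $V$ has rank $2$. Define $z_0$ by~\eqref{eq:z0}, using the case
$(p,e,l)=(3,3,5)$ of Lemma~\ref{lem:steinberg}. Then $N_0=7$. Append
$c^{\otimes(N-7)/2}$ to each factor, and multiply by an integer prime to $3$ to clear the
denominators.

Since $n$ is odd, all of $H^n(X)$ is primitive. By Lemmas~\ref{lem:kappa}
and~\ref{lem:hodge}, the resulting tensor is $\kappa(z)$ for a Hodge class $z$. As above,
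$\theta\kappa(z)$ is nonzero modulo $\mm$. Since $N$ is odd, Part~(a) of
Theorem~\ref{thm:cong} shows that $z$ is not $3$-algebraic.\qed

\subsection{Proof of Part (b) of Theorem~\ref{thm:small}}\label{subsec:two}

Let $m=2m'$ with $m'>1$ odd, and put $\OOO:=\Z_{(2)}[\zeta^2]$. This is a principal ideal
domain in which $m'$ is invertible. We have
$$
V\otimes\OOO=\bigoplus_{a\in\Z/m'}V_a,
$$
where $\gamma^2$ acts on $V_a$ by $\zeta^{2a}$. The module $U:=V_1$ is free of rank $2$,
and the involution $\tau:=\gamma^{m'}$ has determinant $-1$ on it. The module $V_0$ has
rank $1$, and $\tau$ acts on it by $-1$. Let $c^0$ be the component of $c$ in
$V_0\otimes V_0$.

Regard the identity of $U$ and $\tau|_U$ as elements of $U\otimes U^\vee$, and form their
product
$$
P:=\mathrm{id}\cdot\tau\in\Sym^2U\otimes\Sym^2U^\vee.
$$
It is fixed by $\tau\otimes1$ and $1\otimes\tau$. Let $\Delta:=\bigwedge^2U$. The case
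$(p,e,l)=(2,2,3)$ of Lemma~\ref{lem:steinberg}, together with the canonical isomorphism
$U\otimes\Delta^\vee\cong U^\vee$, gives equivariant maps
\begin{align*}
\Sym^2U\otimes\Delta^\vee&\to U\otimes U\otimes U^\vee\otimes U^\vee,\\
\Sym^2U^\vee\otimes\Delta&\to U^\vee\otimes U^\vee\otimes U\otimes U.
\end{align*}
Both are injective modulo every prime above $2$.

We perform the following operations. View $P$ as an element of the tensor product of the
two sources, by means of $\Delta^\vee\otimes\Delta=\OOO$, and apply the two maps. Send each
factor $U^\vee$ to $V_{-1}$ by $c^\sharp$. Append one copy of $c^0$, giving one of its two
tensor factors to each side. Finally, append $(c^0)^{\otimes(N-5)/2}$ to each side. The
result is a tensor
$$
z_1\in\bigl(V_1^{\otimes2}\otimes V_{-1}^{\otimes2}\otimes V_0^{\otimes(N-4)}\bigr)
\otimes\bigl(V_{-1}^{\otimes2}\otimes V_1^{\otimes2}\otimes V_0^{\otimes(N-4)}\bigr).
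$$

On each side, $\gamma^2$ acts trivially. The involution $\tau$ on either side fixes $z_1$,
since it contributes one sign through $\Delta^{\pm1}$ and one through the odd number of
factors $V_0$. Thus $z_1$ is $\gamma$-invariant on each side. It is also $T$-invariant, so
it lies in $\LLL$.

Expand $z_1$ in a basis of $\OOO$ over $\Z_{(2)}$. Since $\LLL$ is defined over $\Q$, the
coefficients again lie in $\LLL$, and they are $\gamma$-invariant on each side. By
Lemmas~\ref{lem:kappa} and~\ref{lem:hodge}, $z_1$ is therefore an $\OOO$-linear combination
of tensors $\kappa(z)$, where the $z$ are Hodge classes in $H^n(X)\otimes H^n(X)$.

Suppose that all these classes are $2$-algebraic, and choose $(O,\mm)$ as in
Theorem~\ref{thm:cong} for all the corresponding cycles at once. Every monomial of
$\theta(z_1)$ has indices congruent to~\eqref{eq:chi}. By Part~(b) of
Theorem~\ref{thm:cong}, all coefficients of $\theta(z_1)$ lie in $\mm$.

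On the other hand, $\theta(z_1)$ is given by the same construction applied to
$(\bigoplus O\ve_a,\gamma,\hat c)$. Modulo $\mm$, the element $P$ becomes
$\mathrm{id}^2\ne0$, all the maps used are injective, and $\theta(c^0)$ is nonzero. Hence
$\theta(z_1)$ is nonzero modulo $\mm$, a contradiction.\qed

\end{document}
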